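\documentclass[notitlepage,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\In}{\operatorname{In}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\lr}{\leftrightarrow}

\title{Only the cuts matter: a comparison principle for percolation,\\ and the phase transition in regular digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-3em}

\begin{abstract}
We prove that, up to a universal constant, undirected bond percolation is the worst case among percolation models with given lower bounds on their cuts. Suppose that in percolation on a weighted graph $G$, every vertex is joined to a target set with probability at least $1/2$. Let $H$ be any union of independent random digraphs on the same vertices, such that the expected number of them leaving each set $S$ is at least a universal constant times the weight of the cut of $S$ in $G$. Then every vertex is likely to reach the target in $H$, and the failure probability is exponentially small in the minimum cut.

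In particular, every Eulerian digraph has the same uniform percolation threshold as its underlying graph, up to a universal constant. This gives oriented versions of the recent theorems that isoperimetry implies percolation, and that $p_c=O(1/d)$ for Cayley graphs of degree $d$ and superlinear growth.

For $d$-regular digraphs on $n$ vertices with $d\ge C\log n$ we also obtain a sharp result. If every cut with at least $d/2$ vertices on each side has at least $Cd\log n$ arcs, then at $p=\frac{1+\epsilon}{d}$ there is typically a giant strong component of the same order as in the binomial random digraph, and all other strong components are of logarithmic order. The cut condition is optimal up to the value of $C$.
\end{abstract}

\section{Introduction}
\subsection{Background and motivation}
For a graph or digraph $G$, let $G_p$ be the random subgraph in which each edge or arc is kept independently with probability $p$. Given $\epsilon>0$, let $y(\epsilon)$ be the positive root of $y=1-e^{-(1+\epsilon)y}$. Erd\H{o}s and R\'enyi \cite{ER} proved that if $G=K_n$ and $p=\frac{1+\epsilon}{n}$, then $G_p$ typically has one component of order $(y(\epsilon)+o(1))n$, while all the others have order $O(\log n)$.

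Much later work asks which features of the host graph cause this behaviour, and the recurring answer is the size of its cuts. Following results on the hypercube \cite{AKS} and on pseudo-random graphs \cite{FKM}, Diskin and Krivelevich \cite{DK} derived the whole Erd\H{o}s--R\'enyi picture for regular graphs of growing degree from mild global expansion and good expansion of small sets. Hartarsky, Severo and Teixeira \cite{HST} proved that a weak isoperimetric inequality forces percolation in any weighted graph, extending the recent solution (see the references there) of a question of Benjamini and Schramm \cite{BS}. In the opposite direction, Easo, Severo and Tassion \cite{EST} showed that a graph which percolates uniformly at some $p<1$ has only exponentially many minimal cutsets of each size around a vertex.

All these results concern independent edges in undirected graphs. For the complete digraph, Karp \cite{Karp} and \L{}uczak \cite{Luc} found a giant strong component of order $(y(\epsilon)^2+o(1))n$ at $p=\frac{1+\epsilon}{n}$. Other random digraphs have been studied since, for example in \cite{CF,HP}, but less is known about deterministic hosts. If every arc comes with its reverse, then the set of descendants of a vertex is distributed as an undirected component \cite{McD}; Alimohammadi, Borgs and Saberi \cite{ABS} treated expanders in this setting. Without such symmetry, the usual arguments break down at their first step. They contract large connected pieces and then join them, whereas a percolated digraph may have no strongly connected pieces to contract until the giant itself appears.

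We ask whether the information on cuts which guarantees undirected percolation also guarantees percolation when the edges are directed, or appear in dependent groups.

\subsection{Main results}
A \emph{weighted graph} $G=(V,w)$ consists of a finite set $V$ and a weight $w(xz)\ge0$ for each unordered pair of vertices. Let $f(S)$ be the total weight of the pairs with exactly one vertex in $S$. Let $G(t)$ be the random graph containing each pair $xz$ independently with probability $1-e^{-tw(xz)}$. A digraph \emph{leaves} a set $S$ if it has an arc from $S$ to $S^C=V\setminus S$. We write $\Out(W)$ for the set of vertices reachable from $W$, including $W$ itself.

Our first result answers the question above for every weighted graph.

\begin{theorem}\label{th:main}
There is an absolute constant $C$ such that the following holds. Let $G=(V,w)$ be a weighted graph and let $O\subseteq V$ be non-empty. Let $H$ be the union of finitely many independent random digraphs $H_i$ on $V$, with arbitrary distributions. Let $\lambda\ge C$, and suppose that
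\begin{enumerate}[(P1)]
\item every $x\in V$ is connected to $O$ in $G(1)$ with probability at least $1/2$; and
\item $\sum_i\PP[H_i\text{ leaves }S]\ge\lambda f(S)$ for every $S\subseteq V\setminus O$.
\end{enumerate}
Put $\Phi(U)=\min\{f(S)\colon U\subseteq S\subseteq V\setminus O\}$. Then, for every $W\subseteq V\setminus O$ and $m\ge0$, in $H$ we have
\[
\PP\big[\Out(W)\cap O=\varnothing\text{ and }\Phi(\Out(W))\ge m\big]\le e^{-\lambda m/8}.
\]
In particular, each vertex reaches $O$ in $H$ with probability at least $1-2^{-\lambda/8}$.
\end{theorem}

There is no assumption on degrees, expansion or symmetry, and the arcs of $H$ need not be related to the edges of $G$. The number $1/2$ in (P1) is immaterial, since taking a union of $k$ independent copies of $G(1)$ raises the failure probability to the $k$th power.

Two features of (P1) are necessary. First, it must hold for every vertex. In a long cycle with unit weights, two adjacent vertices are connected with probability above $1/2$, but after a cyclic orientation one of them almost never reaches the other at any constant rate. Second, $G$ cannot be replaced by a digraph. Take $V=\{0,\dots,n\}$ and $O=\{n\}$, and give all arcs $(i+1,i)$ a huge weight. Adding the arc $(0,n)$ with weight one gives a digraph satisfying (P1). Adding instead all arcs $(i,i+1)$ with weight one gives cuts which are at least as large, yet the weights must then be multiplied by about $\log n$ for $0$ to reach $n$.

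A digraph is \emph{Eulerian} if the in-degree and out-degree of each vertex are finite and equal. Exactly half of the arcs crossing the boundary of a finite set then point outwards, which leads to the following.

\begin{theorem}\label{th:euler}
There is an absolute constant $C$ such that the following holds. Let $D$ be an Eulerian digraph with underlying multigraph $G$. Let $p\in(0,1)$ and $q=1-(1-p)^C\le Cp$.
\begin{enumerate}[(a)]
\item If $D$ is finite, and any two vertices lie in the same component of $G_p$ with probability at least $1/2$, then any two vertices lie in the same strong component of $D_q$ with probability at least $1/2$.
\item If every vertex lies in an infinite component of $G_p$ with probability at least $1/2$, then every vertex has infinitely many descendants in $D_q$ with probability at least $1/2$.
\end{enumerate}
\end{theorem}

The converse statements hold trivially with $q=p$. Thus the uniform thresholds of $D$ and $G$ agree up to a universal constant.

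Next we turn to the setting of \cite{DK}, where one wants the exact location of the transition. A digraph is \emph{$d$-regular} if every vertex has $d$ out-neighbours and $d$ in-neighbours. Here there are no loops or parallel arcs, but opposite arcs are allowed. We write $e(U,U^C)$ for the number of arcs from $U$ to $U^C$, and \textbf{whp} for `with probability tending to one as $n\to\infty$'.

\begin{theorem}\label{th:sharp}
For every $\epsilon\in(0,1)$ there is $C=C(\epsilon)$ such that the following holds. Let $D$ be a $d$-regular digraph on $n$ vertices with $d\ge C\log n$, and suppose that
\begin{equation}\label{eq:cuts}
e(U,U^C)\ge Cd\log n\qquad\text{whenever}\qquad d/2\le|U|\le n/2.
\end{equation}
Let $p=\frac{1+\epsilon}{d}$. Then \textbf{whp} $D_p$ has a strong component $L_1$ of order $(y(\epsilon)^2+o(1))n$, every vertex which does not reach $L_1$ has $O_\epsilon(\log n)$ descendants, and every vertex not reached from $L_1$ has $O_\epsilon(\log n)$ ancestors. In particular, all other strong components have order $O_\epsilon(\log n)$.
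\end{theorem}

The bound in \eqref{eq:cuts} does not grow with $|U|$, so $D$ may be very far from an expander. It cannot be lowered by more than a constant factor.

\begin{theorem}\label{th:tight}
Let $n$ be large, let $100\log n\le d\le\sqrt n$, and suppose that $d+1$ divides $n$. There is a $d$-regular digraph $D$ on $n$ vertices satisfying \eqref{eq:cuts} with $C=1/10$, such that \textbf{whp} every strong component of $D_{2/d}$ has at most $d+1$ vertices.
\end{theorem}

\subsection{Applications and comparison to previous results}
Theorem \ref{th:euler} turns any criterion for uniform percolation into a criterion for oriented percolation. For an infinite digraph, let $\vec p_c$ be the infimum of those $p$ for which every vertex has infinitely many descendants with positive probability. Combining Theorem \ref{th:euler} with \cite{HST} gives the following.

\begin{corollary}\label{cor}
There is an absolute constant $C$ such that the following holds.
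\begin{enumerate}[(a)]
\item Let $D$ be an infinite Eulerian digraph, and let $\phi(k)=\min\{e(S,S^C)\colon k\le|S|<\infty\}$. If $\sigma=\sum_{j\ge0}1/\phi(2^j)$ is finite, then $\vec p_c(D)\le1-e^{-C\sigma}$. In particular, isoperimetric dimension greater than one implies $\vec p_c<1$.
\item Let $D$ be the Cayley digraph of a group which is not virtually cyclic, with respect to any set of $d$ non-identity elements generating it as a group. Then $\vec p_c(D)\le1-e^{-C/d}\le C/d$.
\end{enumerate}
\end{corollary}

Finite hosts work in the same way. For instance, by \cite{AKS} and Theorem \ref{th:euler}, every Eulerian orientation of the hypercube $Q^{2d}$ has a strong component of linear expected order at some $p=O(1/d)$.

Theorem \ref{th:main} covers dependent models as well. For site percolation, let $H_x$ consist of all arcs leaving $x$ if $x$ is retained, and be empty otherwise. For percolation on hypergraphs of any rank, take one $H_i$ per hyperedge. For the model in which every vertex picks $k$ independent random out-neighbours, take one $H_i$ per choice. Comparison theorems such as \cite{LSS} proceed edge by edge, whereas (P2) compares only the cuts. The form of our exponential bound follows the supercritical sharpness theorem of Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST}, which concerns undirected transitive graphs and holds for all $p>p_c$.

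Theorem \ref{th:sharp} is a directed counterpart of \cite[Theorem 3]{DK}. For $C\log n\le d=o(n/\log n)$, the two expansion assumptions made there, with a large enough constant, imply \eqref{eq:cuts}. Our proof is different, as it cannot rely on merging components.

\subsection{Structure of the paper}
Section \ref{s:prelim} collects notation and three standard tools. We prove Theorem \ref{th:main} in Section \ref{s:main}, and deduce Theorem \ref{th:euler} and Corollary \ref{cor} in Section \ref{s:euler}. Theorems \ref{th:sharp} and \ref{th:tight} are proved in Sections \ref{s:sharp} and \ref{s:tight}, independently of Theorem \ref{th:main}. Section \ref{s:disc} lists what remains open.

\section{Preliminaries}\label{s:prelim}
For disjoint sets $X,Y$ in a weighted graph, $w(X,Y)$ is the total weight between them. We write $X\lr Y$ if some vertex of $X$ is connected to some vertex of $Y$. The set of vertices which reach $v$ is $\In(v)$. The cut of $S\sd T$ is the symmetric difference of the cuts of $S$ and $T$, so $f(S\sd T)\le f(S)+f(T)$. The union of independent copies of $G(s)$ and $G(t)$ is distributed as $G(s+t)$. Logarithms are natural, and we omit rounding where it plays no role.

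\begin{lemma}[Harris \cite{Har}]\label{l:harris}
Under a product measure on the subsets of a finite set, increasing events $\mathcal E$ and $\mathcal F$ satisfy $\PP[\mathcal E\cap\mathcal F]\ge\PP[\mathcal E]\,\PP[\mathcal F]$.
\end{lemma}

\begin{lemma}\label{l:mart}
Let $\xi_1,\dots,\xi_N\in\{0,1\}$ be adapted to a filtration $(\mathcal F_t)$, and let $a_t\in[0,1]$ be $\mathcal F_{t-1}$-measurable. Put $X=\sum_ta_t\xi_t$ and $Q=\sum_ta_t\PP[\xi_t=1\mid\mathcal F_{t-1}]$. Then for $|\theta|\le1$,
\[
\EE\exp\{\theta X-(\theta+\theta^2)Q\}\le1.
\]
\end{lemma}
\begin{proof}
For $a,p\in[0,1]$ we have $1+p(e^{\theta a}-1)\le\exp\{(\theta+\theta^2)ap\}$. Condition on the steps one at a time.
\end{proof}

Karger and Stein \cite{KS} showed that, for half-integer $\alpha\ge1$, a connected weighted graph on $n$ vertices has at most $n^{2\alpha}$ cuts of weight at most $\alpha$ times the minimum. Rounding $\alpha$ up and including the two trivial sets gives the following form.

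\begin{lemma}\label{l:karger}
Suppose that a weighted graph on at most $n$ vertices has $f(S)\ge\Lambda>0$ for all $S\ne\varnothing,V$. Then, for every $s\ge0$, at most $4n^{3s/\Lambda}$ sets $S$ satisfy $f(S)\le s$.
\end{lemma}

\section{Proof of Theorem \ref{th:main}}\label{s:main}
Identifying the vertices of $O$, and adding up weights, we may assume that $O=\{o\}$.

A union bound over the sets which $H$ fails to leave diverges already for the complete graph. Instead, we use (P1) to find a small family of sets, which we call \emph{atoms}, from which every set can be assembled with little cancellation.

\begin{proposition}\label{p:atoms}
There is an absolute constant $K$ such that, if (P1) holds, then there is a family $\mathcal A$ of non-empty subsets of $V\setminus\{o\}$ with the following properties.
\begin{enumerate}[(a)]
\item For every $x\in V$, we have $\sum_{A\in\mathcal A\colon x\in A}e^{-Kf(A)}\le1$.
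\item Every $S\subseteq V\setminus\{o\}$ can be written as $A_1\sd\cdots\sd A_k$, with $A_j\in\mathcal A$ and $\sum_jf(A_j)\le3f(S)$.
\end{enumerate}
\end{proposition}

We prove this in Sections \ref{s:firm} and \ref{s:atoms}. In Section \ref{s:search} we search for a set which $H$ does not leave by guessing its atoms one at a time. Each arc leaving the current guess shows where to look for the next atom. The search is therefore fairly likely to succeed if such a set exists, while (P2) makes its success very unlikely.

In Sections \ref{s:firm} and \ref{s:atoms} only, we multiply all weights by $10$; this affects only the value of $K$. Then $\PP[x\not\lr o\text{ in }G(1)]\le2^{-10}$ for every $x$. Since the cut of $S$ is empty in $G(1)$ with probability $e^{-f(S)}$, we have
\begin{equation}\label{eq:min}
f(S)\ge4\qquad\text{for all }S\ne\varnothing,V.
\end{equation}

\subsection{Firm sets are cheap to connect}\label{s:firm}
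Call a non-empty set $X$ \emph{firm} if $w(X_1,X_2)\ge1$ for every partition of $X$ into two non-empty parts. Internal cuts of weight less than one also underlie the notion of cohesion in \cite{HST}. The first two steps of the next proof adapt arguments from \cite{EST}. The third uses a probabilistic version of the maximum adjacency ordering \cite{NI}.

\begin{lemma}\label{l:firm}
Let $X\ne V$ be firm and let $a\in X$, where $a=o$ if $o\in X$. For $Y\subseteq X$ put $\mu(Y)=w(Y,X^C)$, and let $m=\mu(X)=f(X)$. With probability at least $e^{-900m}$, the component $Y$ of $a$ in $G(2)[X]$ satisfies $\mu(Y)\ge0.98m$.
\end{lemma}
\begin{proof}
All connections in this proof are inside $X$.

\emph{Step 1: a small set to which every vertex connects.} Let $Y_x$ be the component of $x$ in $G(1)[X]$. If $a\notin Y_x$ and $\mu(Y_x)<1$, then with conditional probability at least $1/e$ no edge of $G(1)$ joins $Y_x$ to $X^C$, in which case $x$ is not connected to $o$ in $G(1)$. Hence
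\[
\PP[a\notin Y_x,\ \mu(Y_x)<1]\le e\cdot2^{-10}\le1/200.
\]
Start with $R=\{a\}$, and while some $x\in X$ has $\PP[Y_x\cap R=\varnothing]>0.01$, add it to $R$. For each added vertex, with probability at least $1/200$ its component misses all earlier vertices of $R$ and has $\mu$-measure at least one. Such components are distinct, so there are at most $m$ of them. Taking expectations, the final set has size $k\le1+200m\le201m$. Every $x\in X$ is connected to $R$ in $G(1)[X]$ with probability at least $0.99$.

\emph{Step 2: every partition of $R$ is crossed.} We claim that if $R=R_1\sqcup R_2$ with both parts non-empty, then
\begin{equation}\label{eq:cross}
\PP[R_1\lr R_2\text{ in }G(2)[X]]\ge1/7.
\end{equation}
Let $U\supseteq R_1$ be the set of vertices connected to $R_1$ in $G(1)[X]$ with probability at least $1/2$. If $U=X$ we are done. Otherwise $w(U,X\setminus U)\ge1$, so with probability at least $1-1/e$ one copy of $G(1)[X]$ contains an edge $xz$ with $x\in U$ and $z\notin U$. In an independent copy, $x\lr R_1$ has probability at least $1/2$, and $z\lr R_2$ has probability at least $0.49$. By Lemma \ref{l:harris}, the probability in \eqref{eq:cross} is at least $0.245(1-1/e)>1/7$.

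\emph{Step 3: connecting all of $R$.} From now on we work in $G(2)[X]$. Order $R$ as $x_1=a,x_2,\dots,x_k$, where $x_{j+1}$ is a remaining vertex most likely to be connected to $\{x_1,\dots,x_j\}$. Denote this probability by $q_j$.

Fix $s$ such that $J=\{j\colon q_j\le s\}$ is non-empty, and split the ordering into $|J|+1$ intervals by cutting after each $j\in J$. Let $Z$ count the vertices of $R$ connected to an interval earlier than their own. By the greedy choice, $\EE Z\le sk$. Let $Z'$ count the intervals connected to another interval. By \eqref{eq:cross}, $\EE Z'\ge|J|/7$. A component meeting $l\ge2$ intervals contributes at least $l-1\ge l/2$ to $Z$, so $Z'\le2Z$. Therefore $|J|\le14sk$.

It follows that the $i$th smallest of the $q_j$ is at least $i/(14k)$. By Lemma \ref{l:harris}, all of $R$ lies in one component with probability at least
\[
\prod_{j<k}q_j\ge\frac{(k-1)!}{(14k)^{k-1}}\ge(14e)^{-k}\ge e^{-804m}.
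\]
Conditioned on this increasing event, each vertex is still connected to $R$ with probability at least $0.99$. By Markov's inequality, with conditional probability at least $1/2$ the vertices not connected to $a$ have $\mu$-measure at most $0.02m$.
\end{proof}

\subsection{Few sets generate all the cuts}\label{s:atoms}
Call $B\subseteq V\setminus\{o\}$ a \emph{bond} if both $B$ and $B^C$ are firm.

\begin{lemma}\label{l:bonds}
Every non-empty $S\subseteq V\setminus\{o\}$ is a symmetric difference of bonds $B_j$ with $\sum_jf(B_j)\le2f(S)$.
\end{lemma}
\begin{proof}
We show by induction on $f(S)$, which takes finitely many values, that one can achieve $\sum_j(f(B_j)-2)\le f(S)-2$. This suffices by \eqref{eq:min}.

If $S$ is not a bond, then $S$ or $S^C$ splits into non-empty sets $X_1,X_2$ with $w(X_1,X_2)<1$. Let $S_i$ be whichever of $X_i$ and $X_i^C$ avoids $o$. Then $S=S_1\sd S_2$ and
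\[
(f(S_1)-2)+(f(S_2)-2)=f(S)+2w(X_1,X_2)-4<f(S)-2.
\]
By \eqref{eq:min}, both $f(S_i)$ are smaller than $f(S)$, so the induction hypothesis applies to them.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:atoms}]
Call two bonds $B,B'$ \emph{close} if $f(B\sd B')\le0.04(f(B)+f(B'))$. Let $\mathcal A$ be a maximal family of bonds in which no two distinct members are close.

(a) Fix $x$, and let $Y_x$ and $Y_o$ be the components of $x$ and $o$ in $G(2)$. For a bond $B\ni x$, consider the event
\[
\mathcal E_B=\{Y_x\subseteq B,\ Y_o\subseteq B^C,\ w(Y_x,Y_o)\ge0.96f(B)\}.
\]
It holds if $G(2)$ has no edge in the cut of $B$ and the events of Lemma \ref{l:firm} hold for $(B,x)$ and for $(B^C,o)$. These three events are independent, so $\PP[\mathcal E_B]\ge e^{-1802f(B)}$.

If $\mathcal E_B$ and $\mathcal E_{B'}$ both hold, then all pairs between $Y_x$ and $Y_o$ lie in both cuts, and hence
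\[
f(B\sd B')\le f(B)+f(B')-2w(Y_x,Y_o)\le0.04(f(B)+f(B')).
\]
Thus the events $\mathcal E_A$ with $x\in A\in\mathcal A$ are disjoint, which proves (a).

(b) We use induction on $f(S)$, the empty set being trivial. Take bonds $B_j$ as in Lemma \ref{l:bonds}. By maximality, $B_j$ is close to some $A_j\in\mathcal A$. Since $f(A_j)\le f(B_j)+f(A_j\sd B_j)$, we get
\[
f(A_j\sd B_j)\le\tfrac1{12}f(B_j)<f(S)\qquad\text{and}\qquad f(A_j)\le\tfrac{13}{12}f(B_j).
\]
Write $B_j=A_j\sd(A_j\sd B_j)$ and apply the induction hypothesis to $A_j\sd B_j$. The resulting representation of $S$ has total weight at most $\sum_j\frac{13+3}{12}f(B_j)\le3f(S)$.
\end{proof}

\subsection{Searching for a closed set}\label{s:search}
We return to the original weights. By (P1), $f(S)\ge\log2>1/2$ for every non-empty $S\subseteq V\setminus\{o\}$. Put $r(S)=\sum_i\PP[H_i\text{ leaves }S]$. Call $S$ \emph{closed} if $W\subseteq S\subseteq V\setminus\{o\}$ and $H$ does not leave $S$.

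The following randomised search maintains a set $T$, initially empty, and a collection of \emph{revealed} digraphs $H_i$, initially none. Each round first looks for a pair $(x,x')$ showing that $T$ is not closed.
\begin{enumerate}
\item If $W\not\subseteq T$, take $x=x'\in W\setminus T$.
\item Otherwise, if a revealed digraph leaves $T$, take one of its arcs $(x,x')$ leaving $T$.
\item Otherwise, go through the unrevealed $H_i$ in order, asking of each only whether it leaves $T$. At the first positive answer, reveal that digraph and take one of its arcs $(x,x')$ leaving $T$. If there is no positive answer, stop and output $T$, which is closed.
\end{enumerate}
Once a pair is found, pick one of $x,x'$ uniformly at random. Choose each atom $A$ containing the picked vertex with probability $e^{-Kf(A)}$, and \emph{update} $T$ to $T\sd A$. With the remaining probability, abort. This is well defined by Proposition \ref{p:atoms}(a). We also abort if the number of updates exceeds $6\max_Sf(S)$.

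\begin{lemma}\label{l:lower}
Fix an outcome of $(H_i)$ in which $o\notin\Out(W)$. There is a closed set $S$ such that, with probability at least $e^{-(3K+6)f(S)}$, the search outputs $S$ after at most $6f(S)$ updates.
\end{lemma}
\begin{proof}
The set $\Out(W)$ is closed. Among all closed sets $S$ and all their representations $S=A_1\sd\cdots\sd A_k$ by atoms, choose one minimising $M=\sum_jf(A_j)$. By Proposition \ref{p:atoms}(b), $M\le3f(S)$, and so $k\le2M\le6f(S)$.

Suppose that $T$ is the symmetric difference of the sets $A_j$ with $j\in I$, for some $I\subsetneq[k]$. By minimality, $T$ is not closed, so the round finds a pair $(x,x')$. As $S$ is closed, $S$ and $T$ must differ at $x$ or at $x'$. Hence some $A_j$ with $j\notin I$ contains $x$ or $x'$, and the search chooses it with probability at least $\frac12e^{-Kf(A_j)}$. Starting from $I=\varnothing$, the search therefore arrives at $S$ after $k$ updates with probability at least $2^{-k}e^{-KM}$. It then outputs $S$.
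\end{proof}

\begin{lemma}\label{l:upper}
Let $Z=\exp\{r(T)/4-k\}$ if the search outputs $T$ after $k$ updates, and let $Z=0$ if it aborts. Then $\EE Z\le1$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{l:mart} to the answers received in the third step, with all weights equal to one and $\theta=-1/2$. This gives $\EE e^{Q/4-X/2}\le1$.

Suppose that $T$ is output after $k$ updates. Then $X\le k$, and at most $k$ digraphs were revealed. Consider an unrevealed $H_i$. Let $T_1,\dots,T_l=T$ be the sets about which it was asked, and let $p_1,\dots,p_l$ be the corresponding conditional probabilities of a positive answer. By independence, $p_j$ is the probability that a fresh copy of $H_i$ leaves $T_j$, given that it leaves none of $T_1,\dots,T_{j-1}$. Thus $1-\prod_j(1-p_j)$ is the probability that a fresh copy leaves some $T_j$. In particular, $\sum_jp_j$ is at least the probability that it leaves $T$. Summing over the unrevealed digraphs gives $Q\ge r(T)-k$. Hence $Z\le e^{Q/4-X/2}$.
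\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $C=24K+96$. Condition on an outcome of $(H_i)$ with $o\notin\Out(W)$, and take $S$ from Lemma \ref{l:lower}. Being closed, $S$ contains $\Out(W)$. By (P2),
\[
\EE[Z\mid(H_i)]\ge\exp\{(\lambda/4-3K-12)f(S)\}\ge\exp\{\lambda\Phi(\Out(W))/8\}.
\]
The stated bound follows from Lemma \ref{l:upper} and Markov's inequality. For the last assertion, take $W=\{x\}$ and $m=\log2$.
\end{proof}

\section{Proofs of Theorem \ref{th:euler} and Corollary \ref{cor}}\label{s:euler}
\begin{proof}[Proof of Theorem \ref{th:euler}]
Let $t=-\log(1-p)$, and give every edge of $G$ weight $t$, adding the weights of parallel edges. Then $G(1)$ has the same components, in distribution, as $G_p$. Since $D$ is Eulerian, $f(S)=2t\cdot e(S,S^C)$ for every finite $S$.

Represent each arc of $D_q$ as the union of $N$ independent copies, each present with probability $1-e^{-Ct/N}$, and let these copies be the digraphs $H_i$. For large $N$ we have $N(1-e^{-Ct/N})\ge Ct/2$, so (P2) holds with $\lambda=C/4$. Choose $C$ so that Theorem \ref{th:main} applies and $2^{-\lambda/8}\le1/4$.

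For (a), given $u$ and $v$, apply the theorem with $O=\{u\}$ and with $O=\{v\}$. For (b), let $U\ni v$ be finite, let $O$ be its external neighbourhood in $G$, and apply the theorem on the vertex set $U\cup O$. We obtain $\PP[\Out(v)\not\subseteq U]\ge3/4$. Now let $U$ increase to the component of $v$ in $G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) We use the following case of \cite[Theorem 1.1]{HST}. Suppose that in an infinite weighted graph, every finite set of at least $k$ vertices has a cut of weight at least $\psi(k)$, where $\sum_{j\ge0}1/\psi(2^j)\le1/2500$. Then every vertex lies in an infinite component of $G(1)$ with probability at least $1/2$. This applies to the underlying graph of $D$ with weight $1250\sigma$ on each edge, and Theorem \ref{th:euler}(b) finishes the proof.

(b) The underlying simple graph is transitive, has superlinear growth, and has degree at least $d$. By \cite[Theorem 1.7]{HST}, its critical probability is $1-e^{-t_c}$ with $t_c\le C'/d$, for an absolute constant $C'$. By \cite[Theorem 1.1]{DT}, at $p=1-e^{-t}$ with $t>t_c$, each vertex lies in an infinite component with probability at least $(t-t_c)/t$. Take $t=2C'/d$ and apply Theorem \ref{th:euler}(b).
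\end{proof}

\section{Proof of Theorem \ref{th:sharp}}\label{s:sharp}
In this section $D$ satisfies the assumptions of Theorem \ref{th:sharp}, and $f(U)=e(U,U^C)/d$. By regularity, $f$ is the cut function of the underlying multigraph with weight $\frac1{2d}$ on each edge. Adding or removing one vertex changes $f(U)$ by at most one. Moreover,
\begin{equation}\label{eq:f}
f(U)\ge|U|/2\quad\text{if }|U|<d/2,\qquad f(U)\ge C\log n\quad\text{if }|U|,|U^C|\ge d/2.
\end{equation}
The main step is the following dichotomy.

\begin{proposition}\label{p:dich}
Let $\epsilon\in(0,1)$ and $\delta=\epsilon/100$. There is $K=K(\epsilon)$ such that the following holds if $C$ is large enough in terms of $\epsilon$. Let $p=c/d$ with $1+\epsilon\le c\le2$, and let $v\in V$. With probability at least $1-n^{-5}$, in $D_p$ either $|\Out(v)|<2K\log n$, or every vertex has at least $\delta d$ of its in-neighbours in $D$ lying in $\Out(v)$.
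\end{proposition}

In \cite{DK}, components of intermediate order are ruled out because sets of that order expand almost perfectly. Here the explored set need not expand at all. We show, however, that it expands almost perfectly once each vertex is weighted by the proportion of its arcs which avoid the region where the set is dense. For fixed weights, the exploration is very unlikely to stop at such a set. We then show that a small family of weights suffices, so that a union bound applies.

\subsection{A truncated exploration}
For $h\colon V\to\mathbb R$, let $Ph(z)$ be the average of $h$ over the in-neighbours of $z$. By regularity, $\sum_zPh(z)=\sum_zh(z)$.

Start with $S=\{v\}$. As long as possible, query a new arc $(x,z)$ with $x\in S$ and $z\notin S$, such that fewer than $\delta d$ arcs into $z$ have been queried. If the arc is in $D_p$, add $z$ to $S$. From now on, $S\subseteq\Out(v)$ denotes the final set. Define
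\[
g=P\one_S,\qquad\bar g=\min\{g,\delta\},\qquad T_0=\{z\colon g(z)\ge\delta\},\qquad E=f(T_0)+\sum_{z\notin T_0}g(z).
\]
Our aim is to show that $E=O(\log n)$.

Let $d\cdot q(z)$ be the number of queried arcs into $z$. Then $q\le\bar g$, with equality outside $S$, and so
\begin{equation}\label{eq:q}
\bar g-\delta\one_S\le q\le\bar g.
\end{equation}
For a fixed function $a\colon V\to[0,1]$, give each query the weight of its head. Lemma \ref{l:mart} then applies to
\[
X_a=\sum_{z\in S\setminus\{v\}}a(z)\qquad\text{and}\qquad Q_a=c\sum_za(z)q(z).
\]

\begin{lemma}\label{l:point}
Let $\mathcal G$ be the event that $|g-cP\bar g|\le8\delta^2$ at every vertex. Then $\PP[\mathcal G]\ge1-n^{-6}$.
\end{lemma}
\begin{proof}
Let $a$ be the indicator of the in-neighbourhood of $z$. Then $|X_a-dg(z)|\le1$ and $Q_a=cd\cdot Pq(z)\le2\delta d$. Lemma \ref{l:mart} with $\theta=\pm\delta/4$ gives
\[
\PP[|X_a-Q_a|>\delta^2d]\le2e^{-\delta^3d/8}\le n^{-7}.
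\]
So with probability at least $1-n^{-6}$ we have $|g-cPq|\le2\delta^2$ everywhere, and in particular $g\le3\delta$. By \eqref{eq:q}, we then have $0\le P\bar g-Pq\le\delta g\le3\delta^2$, and $\mathcal G$ holds.
\end{proof}

\subsection{The explored set expands under suitable weights}
Put $\eta=\epsilon\delta/200$ and $\gamma=\epsilon^2\delta/600$. Say that $T\subseteq V$ \emph{fits} $S$ if the exceptional set
\[
B=\{z\in T\colon g(z)<\delta\}\cup\{z\notin T\colon g(z)>(1+\epsilon/4)\delta\}
\]
has at most $\eta E$ vertices.

\begin{lemma}\label{l:fit}
For every fixed $T\subseteq V$ and $m>0$, we have $\PP[T\text{ fits }S\text{ and }E\ge m]\le e^{-\gamma m}$.
\end{lemma}
\begin{proof}
Let $a(x)$ be the proportion of out-neighbours of $x$ lying outside $T$. Counting the arcs from $S$ to $T^C$ in two ways, we may put
\[
M=\sum_{x\in S}a(x)=\sum_{z\notin T}g(z).
\]
Note that $X_a\le M$. Since $D$ is Eulerian, $\sum_{x\in T}a(x)=f(T)=\sum_{x\notin T}(1-a(x))$. Therefore
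\begin{align}
\sum_{x\in T}a(x)\bar g(x)&\ge\delta f(T)-|B\cap T|,\label{eq:in}\\
\sum_{x\notin T}a(x)\bar g(x)&\ge\sum_{x\notin T}\bar g(x)-\delta f(T)\ge(1-\epsilon/4)M-|B\setminus T|-\delta f(T).\label{eq:out}
\end{align}
By \eqref{eq:q}, $Q_a/c\ge\sum_xa(x)\bar g(x)-\delta M$. Write $Q'=Q_a+2|B|$. When we add \eqref{eq:in} and \eqref{eq:out}, the terms $\delta f(T)$ cancel, and we obtain
\[
Q'\ge c(1-\epsilon/4-\delta)M\ge(1+2\epsilon/5)M.
\]
Using \eqref{eq:in} alone gives $Q'\ge\delta f(T)-\delta M$, and hence $f(T)\le2Q'/\delta$.

Next, $|T\setminus T_0|\le|B|$, $|T_0\setminus T|\le M/\delta$ and $\sum_{z\notin T_0}g(z)\le M+|B|$. Consequently,
\[
E\le f(T)+2|B|+2M/\delta\le5Q'/\delta.
\]
If $T$ fits $S$, then $2|B|\le2\eta E\le\epsilon Q'/20$, so $Q_a\ge(1-\epsilon/20)Q'$. It follows that $Q_a\ge\delta E/6$ and $Q_a\ge(1+\epsilon/4)M$. The latter gives $X_a\le(1-\epsilon/5)Q_a$. With $\theta=-\epsilon/10$ we get
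\[
\theta X_a-(\theta+\theta^2)Q_a\ge\epsilon^2Q_a/100\ge\gamma E.
\]
Lemma \ref{l:mart} and Markov's inequality complete the proof.
\end{proof}

\subsection{Few weights suffice}
Lemma \ref{l:karger} gives nothing useful for $D$ itself, since a single vertex has $f=1$. We first group the vertices into large parts in a way which nearly respects any given cut. The greedy choice of centres below is a standard device for rounding facility location problems; see, for example, \cite{CGTS}.

\begin{lemma}\label{l:parts}
There is a random map $\pi\colon V\to V$, all of whose non-empty fibres have at least $d/2$ vertices, such that $\EE|U\sd\pi^{-1}(U)|\le8f(U)$ for every $U\subseteq V$.
\end{lemma}
\begin{proof}
The inequality is trivial for $U=\varnothing,V$, and all other sets have $f(U)>0$. By the minimax theorem, it suffices to find, for each distribution on these other sets, a single map $\pi$ with large fibres and
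\[
\sum_x\rho(x,\pi(x))\le8,\qquad\text{where}\qquad\rho(x,z)=\EE_U\frac{|\one_U(x)-\one_U(z)|}{f(U)}.
\]
Note that $\rho$ is a pseudometric. Let $R(x)$ be twice the average distance from $x$ to its out-neighbours. Then $\sum_xR(x)=4$, and at least $d/2$ vertices lie within distance $R(x)$ of $x$.

Go through the vertices in non-decreasing order of $R$, and declare $x$ a centre if its distance from every earlier centre exceeds $2R(x)$. Let $\pi(x)$ be a centre nearest to $x$. Then $\rho(x,\pi(x))\le2R(x)$, which gives the required sum. A centre $z$ is at distance more than $2R(z)$ from every other centre. Hence all vertices within distance $R(z)$ of $z$ are mapped to $z$.
\end{proof}

Put $J=9/(\eta\delta^3)$. Given $\pi$ and $m$, let $\mathcal T(\pi,m)$ be the family of all sets
\begin{equation}\label{eq:T}
T=\{z\colon cP(\delta\one_{T'}+h)(z)\ge(1+\epsilon/8)\delta\},
\end{equation}
where $T'$ is a union of fibres of $\pi$ with $f(T')\le34m$, and $h\colon V\to\{0,\pm\delta d/J\}$ is non-zero on at most $9Jm/(\delta d)$ vertices. By \eqref{eq:f}, contracting the fibres leaves a weighted graph whose cuts all have weight at least $C\log n$. Since also $d\ge C\log n$, Lemma \ref{l:karger} shows that for large $C$,
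\begin{equation}\label{eq:count}
|\mathcal T(\pi,m)|\le4n^{102m/(C\log n)}(2n+1)^{9Jm/(\delta d)}\le4e^{\gamma m/2}.
\end{equation}

\begin{lemma}\label{l:cover}
Fix an outcome of the exploration in which $\mathcal G$ holds and $m\le E<2m$. With probability at least $1/2$ over the choice of $\pi$, some member of $\mathcal T(\pi,m)$ fits $S$.
\end{lemma}
\begin{proof}
Let $T'=\pi^{-1}(T_0)$. With probability at least $1/2$ we have $|T_0\sd T'|\le16f(T_0)\le32m$; assume this. Then $f(T')\le34m$. The function $b=\bar g-\delta\one_{T'}$ satisfies $|b|\le\delta$ and $\sum_x|b(x)|\le2m+32\delta m\le3m$.

We approximate $b$ by sampling. Independently for each $x$, let $h(x)=\operatorname{sign}(b(x))\,\delta d/J$ with probability $J|b(x)|/(\delta d)$, and let $h(x)=0$ otherwise. Then $\EE h=b$, the expected size of the support of $h$ is at most $3Jm/(\delta d)$, and
\[
\sum_z\operatorname{Var}(Ph(z))\le\frac\delta J\sum_zP|b|(z)\le\frac{3\delta m}{J}.
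\]
By Chebyshev's inequality, the expected number of $z$ with $|Ph(z)-Pb(z)|>\delta^2$ is at most $3m/(J\delta^3)=\eta m/3$. By Markov's inequality, some $h$ has support of size at most $9Jm/(\delta d)$ and has at most $\eta m$ such vertices $z$.

At every other vertex, $\mathcal G$ gives $|cP(\delta\one_{T'}+h)-g|\le10\delta^2<\epsilon\delta/8$. None of these other vertices is exceptional for the set $T$ in \eqref{eq:T}, so $T$ fits $S$.
\end{proof}

\subsection{Large sets of descendants are everywhere dense}
\begin{proof}[Proof of Proposition \ref{p:dich}]
Choose $\pi$ independently of $D_p$. By Lemma \ref{l:cover}, Lemma \ref{l:fit} and \eqref{eq:count},
\[
\PP[\mathcal G\text{ and }m\le E<2m]\le2\max_\pi|\mathcal T(\pi,m)|\,e^{-\gamma m}\le8e^{-\gamma m/2}.
\]
Let $K=20/\gamma$, and sum over $m=2^jK\log n$ with $j\ge0$. Together with Lemma \ref{l:point}, this shows that with probability at least $1-n^{-5}$, the event $\mathcal G$ holds and $E<K\log n$. Assume this, and take $C>2K/\delta$. By \eqref{eq:f}, one of $T_0$ and $T_0^C$ has at most $2f(T_0)$ vertices.

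If it is $T_0$, then
\[
|S|=\sum_zg(z)\le|T_0|+\sum_{z\notin T_0}g(z)\le2E<2K\log n<\delta d.
\]
The limit on the number of queries was therefore never reached, and $S=\Out(v)$.

If it is $T_0^C$, then $|T_0^C|\le\delta d$, so $P\bar g\ge\delta(1-\delta)$ everywhere. By $\mathcal G$, we get $g\ge(1+\epsilon)\delta(1-\delta)-8\delta^2\ge\delta$ everywhere, as required.
\end{proof}

\subsection{Proof of Theorem \ref{th:sharp}}
Take $\delta$ and $K$ from Proposition \ref{p:dich} applied with $\epsilon/2$, and let $\ell=\lceil2K\log n\rceil$. Call $v$ \emph{out-large} if $|\Out(v)|\ge\ell$, and \emph{in-large} if $|\In(v)|\ge\ell$. Let $\mathcal B$ be the event that in $D_p$ some out-large vertex fails to reach some in-large vertex. We first show that $\PP[\mathcal B]=o(1)$.

Obtain $D_{p_1}$ from $D_p$ by deleting each arc independently with probability $1/\ell$, so that $p_1d\ge1+\epsilon/2$ for large $n$. Let $\mathcal B'$ be the event that there are an out-large vertex $u$ and an in-large vertex $v$ of $D_{p_1}$, such that $u$ does not reach $v$ in $D_p$. A given out-tree and in-tree, each on $\ell$ vertices, both survive the deletion with probability at least $(1-1/\ell)^{2\ell-2}\ge e^{-2}$. Thus $\PP[\mathcal B]\le e^2\PP[\mathcal B']$.

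\textbf{Whp} the conclusion of Proposition \ref{p:dich} holds for all vertices, both in $D_{p_1}$ and in its reverse. Then every in-large $v$ has $|\In(v)|\ge\delta n$, so for every out-large $u$ there are at least $\delta^2dn$ arcs of $D$ from $\Out(u)$ to $\In(v)$. Given $D_{p_1}$, these arcs lie in $D_p$ independently, each with probability at least $p/\ell$. Hence $\PP[\mathcal B']\le o(1)+n^2e^{-\delta^2n/\ell}=o(1)$.

Let $L_1$ be the set of vertices which are both out-large and in-large in $D_p$. If $\mathcal B$ fails and $L_1$ is non-empty, then $L_1$ is a strong component, every out-large vertex reaches it, and it reaches every in-large vertex. It remains to estimate $|L_1|$, which is a standard local computation.

Fix $k$, and let $Z_k$ count the vertices with $|\Out(v)|\ge k$ and $|\In(v)|\ge k$. Run forward and backward breadth-first searches from two distinct vertices, stopping each search once it has found $k$ vertices. The probability that any search finds an arc joining it to a vertex already seen is $O_k(1/d)$, and only $O(k^2)$ arcs join vertices seen. So, up to an error probability $o(1)$ uniform in the two vertices, the four searches are independent Galton--Watson trees with offspring distribution $\mathrm{Po}(1+\epsilon)$. Let $y_k$ be the probability that such a tree has at least $k$ vertices. Then $\EE Z_k=(y_k^2+o(1))n$ and $\operatorname{Var}Z_k=o(n^2)$. Also, $y_k\to y(\epsilon)$ as $k\to\infty$.

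If $|\Out(v)|=s<\ell$, then the search from $v$ makes at least $s(d-\ell)$ queries and receives only $s-1$ positive answers. For large $C$ we have $(d-\ell)p\ge1+\epsilon/2$, so by Chernoff's bound this has probability $e^{-\Omega(\epsilon^2s)}$. The same holds for $\In(v)$. For large $n$ we have $Z_k\ge|L_1|$, and
\[
\EE[Z_k-|L_1|]\le2n\sum_{s\ge k}e^{-\Omega(\epsilon^2s)}.
\]
Letting first $n$ and then $k$ tend to infinity, we conclude that \textbf{whp} $|L_1|=(y(\epsilon)^2+o(1))n$.\qed

\section{Proof of Theorem \ref{th:tight}}\label{s:tight}
Let $h=\lceil(\log n)/10\rceil$ and $N=n/(d+1)$. On the vertex set $\mathbb Z_N\times\mathbb Z_{d+1}$, join $(i,a)$ to $(i+1,a+s)$ for $1\le s\le h$, and to $(i,a+s)$ for $h<s\le d$. This digraph is $d$-regular. Call the sets $\{i\}\times\mathbb Z_{d+1}$ \emph{blocks}, and call the set of $h(d+1)$ arcs from one block to the next a \emph{link}.

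Let $d/2\le|U|\le n/2$. Round $U$ to a union of blocks $U'$ by majority, and put $t=|U\sd U'|$. At least $t(d/2-h)$ arcs leave $U$ within the blocks. If $U'$ is empty or the whole vertex set, then $t\ge d/2$, and so $e(U,U^C)\ge d^2/8\ge hd$. Otherwise some link leaves $U'$, and at least $h(d+1)-ht$ of its arcs leave $U$. Then $e(U,U^C)\ge hd+t(d/2-2h)\ge hd$. This proves \eqref{eq:cuts} with $C=1/10$.

In $D_{2/d}$, each link is empty with probability $(1-2/d)^{h(d+1)}\ge e^{-3h}=\Omega(n^{-0.3})$, independently of the others. As $N\ge\sqrt n/2$, \textbf{whp} some link is empty. A closed walk meeting two blocks must use every link, so each strong component then lies in a single block.\qed

\section{Discussion}\label{s:disc}
We showed that uniform percolation passes from an undirected graph to any union of independent random digraphs with larger cuts, at the price of a universal constant. For regular digraphs satisfying \eqref{eq:cuts}, we located the transition exactly and determined the orders of the large and the small strong components.

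The constant in Theorem \ref{th:euler} cannot be dropped in general: the oriented square lattice has a larger critical probability than the unoriented one. For regular digraphs of growing degree, however, the local obstructions of such examples disappear. We have not been able to combine the generality of Theorem \ref{th:main} with the precision of Theorem \ref{th:sharp}. In particular, the assumption $d\ge C\log n$ just excludes the Eulerian orientations of the hypercube. A positive answer to the following question would cover them.

\begin{question}
Let $D$ be a $d$-regular digraph with $d\to\infty$, and let $G$ be its underlying multigraph. Suppose that, for every $\epsilon>0$, any two vertices are connected in $G_{(1+\epsilon)/(2d)}$ with probability at least $y(\epsilon)^2-o(1)$. Is it true that, for every $\epsilon>0$, any vertex reaches any other in $D_{(1+\epsilon)/d}$ with probability at least $y(\epsilon)^2-o(1)$?
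\end{question}

\end{document}
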